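\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\wto}{\rightharpoonup}
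\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Fluid limit with non-isothermal boundary]{Large-data fluid limit of a rarefied gas driven by a non-isothermal and moving boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cutoff Boltzmann equation in a bounded three-dimensional domain with diffuse reflection. The temperature and the tangential velocity of the wall vary by an amount proportional to the Knudsen number $\ep$, with arbitrarily large constants. For all soft and hard potentials, we prove that the fluctuations of DiPerna--Lions solutions converge along subsequences, globally in time, to Leray--Hopf solutions of the incompressible Navier--Stokes--Fourier system whose Dirichlet data are those of the wall. Neither the initial fluctuation nor the wall data need be small. The main step is a bound of order $\ep^2$ on the relative entropy, for which the $H$-theorem alone gives only order $\ep$. We obtain it by lifting the wall data into a truncated part of the density and showing that the remaining part exchanges a negligible amount of entropy with the wall.
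\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Boltzmann equation}
Let $\Omega\subset\R^3$ be a bounded connected domain with smooth boundary. On the diffusive time scale, the density $F(t,x,v)\ge0$ of a gas with Knudsen number $\ep$ solves
\begin{equation}\label{BE}
\ep\pa_tF+v\cdot\na_xF=\ep^{-1}Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
where
\[
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}B\,(F'F_1'-FF_1)\dd\omega\dd v_1 .
\]
Here $F_1,F',F_1'$ are the values of $F$ at $v_1$, at $v'=v-((v-v_1)\cdot\omega)\omega$ and at $v_1'=v+v_1-v'$. We assume Grad's cutoff:
\[
B=|v-v_1|^\kappa\, b\Big(\omega\cdot\frac{v-v_1}{|v-v_1|}\Big),\qquad -3<\kappa\le1,
\]
with $b$ even and $0<b(s)\le C|s|$ for a.e.\ $s$. This covers all soft potentials as well as hard spheres. The function $\ep^{-1}F(\ep t,x,v)$ solves the unscaled equation studied in \cite{DHWZ}. Thus \eqref{BE} follows a gas of mass of order $\ep^{-1}$ over times of order $\ep^{-1}$.

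\subsection{Diffuse reflection boundary condition}
Let $n$ be a smooth vector field on $\bar\Omega$ that equals $-\na\operatorname{dist}(\cdot,\pa\Omega)$ near $\pa\Omega$. The wall has temperature $T_w=1+\ep\theta_w$ and velocity $\ep u_w$. The functions $\theta_w$ and $u_w$ are smooth on $[0,\infty)\times\pa\Omega$, bounded together with their derivatives, and $u_w\cdot n=0$. For $x\in\pa\Omega$ and $v\cdot n<0$ we impose
\begin{equation}\label{BC}
F=J\mu_w,\qquad J=\int_{v\cdot n>0}F\,v\cdot n\dd v,\qquad
\mu_w=\frac1{2\pi T_w^2}\,e^{-\frac{|v-\ep u_w|^2}{2T_w}} .
\end{equation}
The reference state is $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, for which $J=c_0:=(2\pi)^{-1/2}$. We write
\[
[f]_n=\int_{\R^3}f\,v\cdot n\dd v,\qquad
\varphi_w=u_w\cdot v+\theta_w\frac{|v|^2-5}{2}\qquad\text{on }\pa\Omega .
\]
Note that $[F]_n=0$, and that $\log(\mu_w/\mu)-\ep T_w^{-1}\varphi_w$ does not depend on $v$.

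\subsection{Main results}
Large solutions are constructed as in \cite{DL}, by replacing $B$ with
\[
B_N=\frac{\min\{B,N\}}{1+N^{-1}\int F\dd v},\qquad 1\le N<\infty .
\]
We put $B_\infty=B$ and denote the resulting collision operator by $Q_N$. With $\Psi(a|b)=a\log(a/b)-a+b$, the relative entropy and its dissipation in the gas and at the wall are
\begin{gather*}
H(F)=\iint\Psi(F|\mu)\dd v\dd x,\qquad
D_w=\int_{v\cdot n>0}\Psi(F|J\mu_w)\,v\cdot n\dd v,\\
D=\frac14\int B_N(F'F_1'-FF_1)\log\frac{F'F_1'}{FF_1}\dd\omega\dd v_1\dd v .
\end{gather*}

\begin{definition}\label{def}
Let $1\le N\le\infty$ and $H(F_0)<\infty$. A nonnegative $F\in C([0,\infty);L^1)$ is an \emph{admissible solution of index $N$} if the following hold.
\begin{itemize}
\item[(i)] Along almost every characteristic, up to its end points, the gain and loss terms are integrable and $F$ is absolutely continuous and solves \eqref{BE} with $Q_N$ in place of $Q$. The traces satisfy \eqref{BC}, and $\jv^2F|v\cdot n|$ is integrable on $(0,T)\times\pa\Omega\times\R^3$ for all $T$.
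\item[(ii)] The total mass is conserved, and for all $t\geq0$
\begin{equation}\label{mom}
\ep\iint (v\cdot n)F\Big|_0^t+\int_0^t\!\!\int_{\pa\Omega}[(v\cdot n)F]_n=\int_0^t\!\!\iint F\,v\cdot\na_x(v\cdot n).
\end{equation}
\item[(iii)] For all $t\ge0$,
\begin{equation}\label{ent}
H(F(t))+\frac1{\ep^2}\int_0^t\!\!\int_\Omega D+\int_0^t\!\!\int_{\pa\Omega}\Big(\frac{D_w}{\ep}+\frac{[\varphi_wF]_n}{T_w}\Big)\le H(F_0).
\end{equation}
\end{itemize}
\end{definition}

Conditions (ii) and (iii) are the usual balance laws of mass, normal momentum and entropy. For $N<\infty$, admissible solutions exist for every datum (Proposition \ref{exist}), and Theorem \ref{thm1} below makes them weakly compact in $L^1$, locally in time. We call any weak limit as $N\to\infty$, with $\ep$ and $F_0$ fixed, a \emph{DiPerna--Lions solution}. Such a limit is a renormalized solution of \eqref{BE} by \cite{DL}; see \cite{AM,Mi} for the passage to the limit at the wall. Our proofs do not rely on these facts.

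The first result is the entropy estimate.

\begin{theorem}\label{thm1}
There are $\ep_0,C>0$, depending only on $\Omega$, $B$, $u_w$ and $\theta_w$, such that for $0<\ep\le\ep_0$ every admissible solution of any index satisfies
\begin{equation}\label{main}
H(F(t))+\frac1{\ep^2}\int_0^t\!\!\int_\Omega D+\frac1\ep\int_0^t\!\!\int_{\pa\Omega}D_w\le Ce^{Ct}\big(\ep^2+H(F_0)\big),\qquad t\ge0 .
\end{equation}
The same bound on $H(F(t))$ holds, for a.e.\ $t$, for DiPerna--Lions solutions.
\end{theorem}

The second result identifies the dynamics as $\ep\to0$. Put $\CM\theta=\theta-\frac{2}{5|\Omega|}\int_\Omega\theta\dd x$. The limit system is
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\pa_tu+u\cdot\na u+\na P=\nu_*\Delta u,\qquad \dv u=0,\\
&\pa_t\CM\theta+u\cdot\na\theta=k_*\Delta\theta,\\
&u=u_w,\quad\theta=\theta_w\quad\text{on }\pa\Omega,
\end{aligned}\right.
\end{equation}
with $\nu_*,k_*>0$ given by \eqref{coef}. A \emph{lifting} is a smooth pair $(\bar u,\bar\theta)$ on $[0,T]\times\bar\Omega$ with $\dv\bar u=0$ and boundary values $(u_w,\theta_w)$. Liftings exist because $u_w\cdot n=0$. Given one, we set
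\[
E(t)=\int_\Omega\Big(\frac12|u-\bar u|^2+\frac54(\theta-\bar\theta)\CM(\theta-\bar\theta)\Big)\dd x ,
\]
which is equivalent to $\|(u-\bar u,\theta-\bar\theta)\|_{L^2}^2$. Let $\mathbb P$ be the Leray projection in $L^2(\Omega)$.

\begin{theorem}\label{thm2}
Let $\ep\to0$ along a sequence. Suppose that $F_{0,\ep}\ge0$ has total mass $|\Omega|$ and that
\[
\ep^{-2}H(F_{0,\ep})\to H_0<\infty,\qquad \ep^{-1}(F_{0,\ep}-\mu)\wto g_0\mu\quad\text{weakly in }L^1 .
\]
Let $F_\ep$ be DiPerna--Lions solutions, or admissible solutions of index $N_\ep\to\infty$, with these data. Then, along a subsequence and for every $T$,
\[
\frac{F_\ep-\mu}{\ep}\wto\Big(\rho+u\cdot v+\theta\frac{|v|^2-3}2\Big)\mu
\]
weakly in $L^1((0,T)\times\Omega\times\R^3;\jv^2\dd v\dd x\dd t)$, where $\rho=|\Omega|^{-1}\int_\Omega\theta\dd x-\theta$. The pair $(u,\theta)$ belongs to $C_w([0,T];L^2)\cap L^2(0,T;H^1)$ and is a weak solution of \eqref{NSF} with
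\[
u(0)=\mathbb P\int vg_0\mu\dd v,\qquad \CM\theta(0)=\frac15\int(|v|^2-5)g_0\mu\dd v .
\]
Moreover, for every lifting and a.e.\ $t$,
\begin{multline}\label{energy}
E(t)+\int_0^t\!\!\int_\Omega\Big(\nu_*\na u:\na(u-\bar u)+\frac52k_*\na\theta\cdot\na(\theta-\bar\theta)\Big)\le E(0)+d_0\\
-\int_0^t\!\!\int_\Omega\Big((\pa_t\bar u+u\cdot\na\bar u)\cdot(u-\bar u)+\frac52(\pa_t\CM\bar\theta+u\cdot\na\bar\theta)(\theta-\bar\theta)\Big),
\end{multline}
where $d_0=H_0-\int_\Omega\big(\frac12|u(0)|^2+\frac54\theta(0)\CM\theta(0)\big)\dd x$.
\end{theorem}

For well-prepared data, that is, when $d_0=0$, \eqref{energy} is the Leray--Hopf inequality for the boundary value problem. It has the usual consequences.

\begin{corollary}\label{cor}
Consider the setting of Theorem \ref{thm2}.
\begin{itemize}
\item[(1)] If $d_0=0$ and \eqref{NSF} has a smooth solution on $[0,T]\times\bar\Omega$ with the same initial values, then the whole sequence converges to it on $(0,T)$.
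\item[(2)] There is $c_*=c_*(\Omega,B)>0$ such that, if \eqref{NSF} has a smooth steady solution $(u_s,\theta_s)$ with $\|\na u_s\|_{L^\infty}+\|\na\theta_s\|_{L^\infty}\le c_*$, then for all initial data
\[
\int_0^\infty\big(\|u-u_s\|_{H^1}^2+\|\theta-\theta_s\|_{H^1}^2\big)\dd t<\infty .
\]
\end{itemize}
\end{corollary}

\begin{remark}\leavevmode
\begin{itemize}
\item[(a)] In Theorems \ref{thm1} and \ref{thm2} the Reynolds and P\'eclet numbers are arbitrary, and $\Omega$ need not be convex. Any $(u(0),\theta(0))\in L^2$ with $\mathbb Pu(0)=u(0)$ occurs with $d_0=0$: take the corresponding infinitesimal Maxwellian, truncate it at height $\ep^{-1/2}$ and subtract its mean.
\item[(b)] The nonlocal term in $\CM$ reflects that the vessel conserves mass but not energy, so that the leading pressure $\rho+\theta$ varies in time. The same term was found in \cite{BFO} in the low Mach number limit of compressible fluids.
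\item[(c)] For a wall at rest with time-independent temperature, $u_s=0$ and $\theta_s$ is harmonic, so part (2) of the corollary gives relaxation to Fourier's profile. The limit $\ep\to0$ is taken first. We do not prove that large solutions approach the kinetic steady state for fixed $\ep$.
\end{itemize}
\end{remark}

\subsection{Comments and literature}\leavevmode

\medskip\noindent(a) \emph{Non-isothermal boundary.}
Steady states near a Maxwellian, and their stability under small perturbations, were obtained by Esposito, Guo, Kim and Marra \cite{EGKM} for hard potentials. Duan, Huang, Wang and Zhang \cite{DHWZ} treated soft potentials and also allowed perturbations of large amplitude that are small in $L^p$. Recent work covers Maxwell's boundary condition \cite{Me}, non-isothermal Couette flow \cite{CZ} and the Landau equation \cite{KS}. The Navier--Stokes--Fourier limit with wall temperature $1+\ep\theta_w$ was proved in \cite{EGKM2} for small $\theta_w$ and small data. All these results are perturbative. For large data, global weak solutions go back to Arkeryd and Cercignani \cite{AC} and Arkeryd and Maslova \cite{AM}. Their estimates do not control fluctuations of size $\ep$.

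\medskip\noindent(b) \emph{Fluid limits for large data.}
The derivation of Leray solutions from DiPerna--Lions solutions was begun by Bardos, Golse and Levermore \cite{BGL} and continued by Lions and Masmoudi \cite{LM2}. It was achieved by Golse and Saint-Raymond \cite{GSR1,GSR2}, and extended to soft potentials by Levermore and Masmoudi \cite{LeM}. Bounded domains were treated by Masmoudi and Saint-Raymond \cite{MSR}, Saint-Raymond \cite{SR}, Jiang and Masmoudi \cite{JM}, and Jiang and Zhang \cite{JZ}. In these works the boundary is in equilibrium with $\mu$, or is close enough to it that the limit has homogeneous boundary conditions, and the bound $H=O(\ep^2)$ comes directly from the entropy inequality. To our knowledge, Theorem \ref{thm2} is the first result of this kind for flows that are driven by the wall.

\subsection{Strategy of the proof}
The last term on the left of \eqref{ent} contains the heat flux and the power of the wall, and it has no sign. The Cauchy--Schwarz inequality bounds it by $D_w/\ep+C\ep J$. Since $J$ is of order one, this yields only $H=O(\ep)$.

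For fluid equations one would lift the wall data into the domain, as in Hopf \cite{Ho} or in the ballistic energy of \cite{CF}. Here that produces the heat flux $\int v|v|^2F\dd v$, which the entropy does not control. We therefore apply the lifting only to $\Gamma=\min\{F,10\mu\}$. The heat flux of $\Gamma$ and the failure of $\Gamma$ to satisfy the conservation laws are both bounded \emph{linearly} by the entropy and its dissipation. What remains at the wall is $\ep J$ restricted to the set where $J$ is large. The normal momentum balance for the excess $(F-2\mu)_+$ shows that this term is $O(\ep^3)$. Gronwall's inequality then gives Theorem \ref{thm1}.

For Theorem \ref{thm2} we use the square-root fluctuation and the relaxation estimate of \cite{GSR2}, the treatment of acoustic waves of \cite{LM1}, and a trace argument in the spirit of \cite{MSR}. We need uniform integrability up to the boundary and prove it directly. The part of the source that lies only in $L^1$ has size $\ep$, while the truncated fluctuation is bounded by $C/\ep$. This lets us use the $L^2$ averaging lemma of \cite{GLPS} in place of averaging in $L^1$.

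\subsection{Plan of the paper}
Section 2 contains estimates in the velocity variable. Theorem \ref{thm1} is proved in Section 3. Section 4 establishes compactness, and Section 5 proves Theorem \ref{thm2} and Corollary \ref{cor}. The appendix constructs admissible solutions.

\subsection{Notations}
We write $\jv=(1+|v|^2)^{1/2}$, $\CT=\ep\pa_t+v\cdot\na_x$, $\dd\Sigma=\dd\omega\dd v_1\dd v$ and $V_R=\{|v|\le R\}$. The norm and inner product of $L^2(\R^3_v)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. With $\kappa_-=\min\{\kappa,0\}$, we put $\|f\|_-=\|\jv^{\kappa_-/2}f\|$. A collision invariant is a linear combination of $1$, $v$ and $|v|^2$. Unless stated otherwise, constants in $\lesssim$ do not depend on $\ep$, $N$ or $F$. We use the elementary inequalities
\begin{equation}\label{young}
(\sqrt a-\sqrt b)^2\le\Psi(a|b),\qquad s(a-b)\le\Psi(a|b)+b(e^s-1-s)\quad(s\in\R).
\end{equation}

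\section{Preliminaries}

\subsection{Basic properties of $L$}
Put $\delta f=f+f_1-f'-f_1'$ and $\ell(f)=\sqrt{\mu\mu_1}\,\delta(f/\sqrt\mu)$. The linearized operator is
\[
Lf=\iint B\sqrt{\mu_1}\,\ell(f)\dd\omega\dd v_1=\nu f-Kf,
\]
where $\nu(v)$ is comparable to $\jv^\kappa$ and $K$ is bounded on $L^2$. Its null space consists of the collision invariants multiplied by $\sqrt\mu$. Let $\bP$ be the orthogonal projection onto it, and put $f^\perp=f-\bP f$. By \cite{Gr} for $\kappa\ge0$ and \cite{Guo} for $\kappa<0$,
\begin{equation}\label{coer}
\langle Lf,f\rangle=\frac14\int B\,\ell(f)^2\dd\Sigma\gtrsim\|\sqrt\nu f^\perp\|^2\qquad\text{if }\sqrt\nu f\in L^2 .
\end{equation}
Let $\sA=v\otimes v-\frac13|v|^2I$ and $\sB=\frac12(|v|^2-5)v$. Both $\sA\sqrt\mu$ and $\sB\sqrt\mu$ are orthogonal to the null space. By \eqref{coer} and rotation invariance, there are $\nu_*,k_*>0$ with
\begin{equation}\label{coef}
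\begin{aligned}
\langle\sA_{ij}\sqrt\mu,L^{-1}(\sA_{kl}\sqrt\mu)\rangle&=\nu_*\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\\
\langle\sB_i\sqrt\mu,L^{-1}(\sB_j\sqrt\mu)\rangle&=\tfrac52k_*\delta_{ij}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem21}
If $\|f\|_-<\infty$, then $\|f^\perp\|_-^2\lesssim\int\min\{B,1\}\,\ell(f)^2\dd\Sigma$.
\end{lemma}

\begin{proof}
We may assume $f=f^\perp$. Apply \eqref{coer} to the kernel $|v-v_1|^{\kappa_-}b$. The region $|v-v_1|\le\eta$ contributes at most $C\eta^{3+\kappa_-}\|f\|_-^2$, which is absorbed for small $\eta$. Outside this region the kernel is at most $C_\eta\min\{B,1\}$.
\end{proof}

\subsection{Estimates on collision operators}
In this subsection $(t,x)$ is fixed. Put
\[
h=\sqrt F-\sqrt\mu,\quad p=FF_1,\quad q=\sqrt{p'}-\sqrt p,\quad
\mathfrak h=\int\Psi(F|\mu)\dd v,\quad \mathfrak e=\mathfrak h+\sqrt D .
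\]
Then $\|h\|^2\le\mathfrak h$, and
\begin{equation}\label{q}
\int B_Nq^2\dd\Sigma\le D,\qquad q=-\ell(h)+h'h_1'-hh_1 .
\end{equation}

\begin{lemma}\label{lem22}
It holds that
\begin{gather}
\|h^\perp\|_-\lesssim\sqrt D+\|h\|^2,\label{relax}\\
\int\Big(\mu^{-1/3}\min\{h^2,\sqrt\mu|h|\}+\jv^2h^2\Big)\dd v\lesssim\mathfrak e .\label{weight}
\end{gather}
\end{lemma}

\begin{proof}
If $\int F\dd v\le2$, then $B_N\ge\frac13\min\{B,1\}$, and \eqref{relax} follows from Lemma \ref{lem21} and \eqref{q}. Otherwise $\|h\|\ge\sqrt2-1$, so that $\|h^\perp\|_-\le\|h\|\lesssim\|h\|^2$.

Next, $\min\{h^2,\sqrt\mu|h|\}\le4(\bP h)^2+2\sqrt\mu|h^\perp|$ and $|\bP h|\lesssim\|h\|\jv^2\sqrt\mu$. With \eqref{relax}, this bounds the first term of \eqref{weight}. Where $F\le\max\{2\mu,\mu^{4/5}\}$ we have $|h|\lesssim\mu^{2/5}$, so the second integrand is dominated by the first. Elsewhere $\jv^2h^2\le\jv^2F\lesssim\Psi(F|\mu)$.
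\end{proof}

For $\Lambda\in\{2,10\}$ define
\[
S=\{v:F>\Lambda\mu\},\quad\chi=1-\one_S,\quad\Gamma=\min\{F,\Lambda\mu\},\quad
Z=\int_S(\jv F+\mu^{3/4})\dd v .
\]
On $S$ we have $F\lesssim h^2$ and $\mu\lesssim\min\{h^2,\sqrt\mu|h|\}$. Hence \eqref{weight} gives
\begin{equation}\label{dense}
Z\lesssim\int_S(\jv^2F+\mu^{2/3})\dd v\lesssim\mathfrak e .
\end{equation}
We also need a bound that does not involve $D$. Split $S$ according to whether $F\le\mu^{4/5}$, and use H\"older's inequality with $\int_S\mu\dd v\lesssim\mathfrak h$. This gives
\begin{equation}\label{dense2}
\int_S\jv^2F\dd v\lesssim\mathfrak h+\int_S\mu^{3/4}\dd v\lesssim\mathfrak h+\mathfrak h^{2/3}.
\end{equation}
Finally,
\begin{equation}\label{r}
\Gamma-\mu=2\sqrt\mu\,h+r,\qquad r=h^2\ \text{ outside }S,\qquad|r|\lesssim\min\{h^2,\sqrt\mu|h|\}.
\end{equation}

\begin{lemma}\label{lem23}
For every collision invariant $\xi$ with $|\xi|\le\jv^2$,
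\begin{equation}\label{defect}
\Big|\int\xi\chi Q_N\dd v\Big|\lesssim D+\sqrt{DZ}.
\end{equation}
Moreover,
\begin{equation}\label{flux}
\Big|\int\sA(\Gamma-\mu)\dd v\Big|+\Big|\int\sB(\Gamma-\mu)\dd v\Big|\lesssim\mathfrak e .
\end{equation}
\end{lemma}

\begin{proof}
By considering separately the cases $p'\ge e^{\jv^2/10}p$ and $p'<e^{\jv^2/10}p$, we find
\begin{equation}\label{split}
\jv^2|p'-p|\le10(p'-p)\log\frac{p'}p+2\jv^2e^{\jv^2/20}|q|\sqrt p .
\end{equation}
In particular, $\int B_N\chi\jv^2|p'-p|\dd\Sigma\lesssim D+\int\jv F\dd v$, so we may symmetrize:
\[
\int\xi\chi Q_N\dd v=\frac14\int B_N(p'-p)\,\delta(\chi\xi)\dd\Sigma .
\]
The integrand vanishes outside the set $I$ of collisions in which at least one of the four velocities lies in $S$. The set $I$ is invariant under the collision symmetries. By \eqref{split} and \eqref{q}, the integral is therefore at most $C(D+\sqrt{DX})$, where
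\[
X=\int_IB\chi\jv^4e^{\jv^2/10}FF_1\dd\Sigma\lesssim\int_IB\chi\jv^4\mu^{4/5}F_1\dd\Sigma .
\]
The part with $v_1\in S$ is at most $C\int_S\jv F\dd v$. In the remaining part, $v'$ or $v_1'$ lies in $S$, and $\jv^4\mu^{4/5}F_1\lesssim(\mu\mu_1)^{7/9}=(\mu'\mu_1')^{7/9}$. Changing to the primed variables bounds this part by $C\int_S\mu^{3/4}\dd v$. Thus $X\lesssim Z$, which proves \eqref{defect}.

For \eqref{flux}, insert \eqref{r}. Only $h^\perp$ contributes to the linear term, and Lemma \ref{lem22} bounds both terms.
\end{proof}

\section{Uniform entropy estimate}

\subsection{Truncated conservation laws}
Let $F$ be an admissible solution. From now on $\Lambda=10$, except in Lemma \ref{lem32}. We use the scaled quantities
\[
\CH(t)=\frac{H(F(t))}{\ep^2},\quad\CD=\frac D{\ep^4},\quad\CD_w=\frac{D_w}{\ep^3},\quad\CE=\frac{\mathfrak e}{\ep^2},\quad\CZ=\frac Z{\ep^2},\quad\hat h=\frac h\ep .
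\]
The truncated fluctuation $y=(\Gamma-\mu)/(\ep\mu)$ satisfies $|y|\le9/\ep$ and $|y|\sqrt\mu\lesssim|\hat h|$. Define $\rho_\ep,u_\ep,\theta_\ep$ by
\[
\bP(y\sqrt\mu)=a_\ep\sqrt\mu,\qquad a_\ep=\rho_\ep+u_\ep\cdot v+\theta_\ep\frac{|v|^2-3}2 ,
\]
and put
\[
\sigma_\ep=\frac32\theta_\ep-\rho_\ep,\qquad\sA_\ep=\frac1\ep\int\sA y\mu\dd v,\qquad\sB_\ep=\frac1\ep\int\sB y\mu\dd v .
\]
By \eqref{dense} and \eqref{flux},
\begin{equation}\label{linear}
|\sA_\ep|+|\sB_\ep|+\CZ\lesssim\CE,\qquad \int_\Omega\CE\dd x=\CH+\int_\Omega\sqrt\CD\dd x .
\end{equation}

Along characteristics, $\CT\Gamma=\ep^{-1}\chi Q_N$. By \eqref{ent}, $\CH$ is locally bounded and $D$ is locally integrable in time, so \eqref{split} shows that $\jv^2\chi Q_N$ is integrable on $(0,T)\times\Omega\times\R^3$. Let $\xi(t,x,v)$ be a collision invariant with smooth coefficients. Green's formula and \eqref{defect} give
\begin{equation}\label{cons}
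\begin{gathered}
\frac{\mathrm d}{\mathrm dt}\iint\xi y\mu=\iint\Big(\pa_t\xi+\frac1\ep v\cdot\na_x\xi\Big)y\mu-\frac1{\ep^2}\int_{\pa\Omega}[\xi(\Gamma-\mu)]_n+\mathfrak d_\xi,\\
|\mathfrak d_\xi|\lesssim\int_\Omega\big(\ep\CD+\sqrt{\CD\CZ}\big)\dd x .
\end{gathered}
\end{equation}
If $\xi=w\cdot v+\frac12\vartheta(|v|^2-5)$ with $\dv w=0$, then
\begin{equation}\label{slow}
\int\xi y\mu\dd v=w\cdot u_\ep+\vartheta\sigma_\ep,\qquad
\frac1\ep\int(v\cdot\na_x\xi)\,y\mu\dd v=\na w:\sA_\ep+\na\vartheta\cdot\sB_\ep .
\end{equation}

\subsection{Estimates at the wall}
Put $F_w=J\mu_w$ for all $v\in\R^3$. We call $\xi$ \emph{even} if on $\pa\Omega$ it is invariant under $v\mapsto v-2(v\cdot n)n$. Since $u_w$ is tangent, $\varphi_w$ and $F_w$ are even, and so is $\mu$.

\begin{lemma}\label{lem31}
If $\xi$ is even and $|\xi|\lesssim\jv^2$, then
\begin{equation}\label{wall1}
|[\xi(\Gamma-\mu)]_n|\lesssim\sqrt{D_w}.
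\end{equation}
For small $\ep$ we also have
\begin{equation}\label{wall2}
\frac1{\ep^2}\Big|\frac{[\varphi_wF]_n}{T_w}-[\varphi_w(\Gamma-\mu)]_n\Big|\le\frac12\CD_w+C\ep+\frac C\ep J\one_{\{J>4c_0\}} .
\end{equation}
\end{lemma}

\begin{proof}
By evenness and \eqref{BC},
\[
[\xi(\Gamma-\mu)]_n=\int_{v\cdot n>0}\xi\big(\Gamma-\min\{F_w,10\mu\}\big)v\cdot n\dd v .
\]
Since
\begin{equation}\label{lip}
\big|\Gamma-\min\{F_w,10\mu\}\big|\le2\sqrt{10\mu}\,|\sqrt F-\sqrt{F_w}|,
\end{equation}
the Cauchy--Schwarz inequality and \eqref{young} give \eqref{wall1}.

The expression between bars in \eqref{wall2} equals
\[
(T_w^{-1}-1)[\varphi_w(\Gamma-\mu)]_n+T_w^{-1}[\varphi_w(F-10\mu)_+]_n .
\]
By \eqref{wall1}, the first term is at most $D_w/(4\ep)+C\ep^3$ in absolute value. By evenness, the second is at most
\[
C_1\int_{v\cdot n>0}\jv^2|F-F_w|\,\one_{\{\max\{F,F_w\}>10\mu\}}\,v\cdot n\dd v .
\]
Using \eqref{young} with $s=\pm4C_1\ep\jv^2$, we obtain
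\begin{equation}\label{wy}
C_1\jv^2|F-F_w|\le\frac1{4\ep}\Psi(F|F_w)+C\ep\jv^4e^{4C_1\ep\jv^2}J\mu_w .
\end{equation}
If $J>4c_0$, integration gives the bound $D_w/(4\ep)+C\ep J$.

Suppose that $J\le4c_0$. On $|v|>\ep^{-1/4}$ we use \eqref{wy} again, and its last term contributes $O(\ep^3)$. On $|v|\le\ep^{-1/4}$ we have $F_w\le5\mu$ for small $\ep$. There the indicator forces $F\ge2F_w$, so that
\[
C_1\jv^2|F-F_w|\le C\ep^{-1/2}\Psi(F|F_w)\le\frac1{4\ep}\Psi(F|F_w).
\]
Adding the bounds and dividing by $\ep^2$ proves \eqref{wall2}.
\end{proof}

The next lemma shows that the last term of \eqref{wall2} is of lower order.

\begin{lemma}\label{lem32}
For small $\ep$,
\[
\frac1\ep\int_0^t\!\!\int_{\pa\Omega}J\one_{\{J>4c_0\}}\lesssim\ep\big(1+\CH(0)+\CH(t)\big)+\ep\int_0^t\!\!\int_\Omega(\CE+\CD).
\]
\end{lemma}

\begin{proof}
Take $\Lambda=2$, and subtract Green's formula for $(v\cdot n)\Gamma$ from \eqref{mom}. For $f=(F-2\mu)_+$ this gives
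\[
\int_0^t\!\!\int_{\pa\Omega}\int(v\cdot n)^2f=-\ep\iint(v\cdot n)f\Big|_0^t+\int_0^t\!\!\iint f\,v\cdot\na_x(v\cdot n)-\frac1\ep\int_0^t\!\!\iint(v\cdot n)\chi Q_N .
\]
If $J>4c_0$, then $f\ge J\mu/(4c_0)$ for incoming velocities with $|v|\le1$. Hence the left side is at least $c\int_0^t\int_{\pa\Omega}J\one_{\{J>4c_0\}}$.

By \eqref{dense2}, the first term on the right is at most $C\ep(H+H^{2/3})\lesssim\ep^2(1+\CH)$, summed over the times $0$ and $t$. By \eqref{dense} and \eqref{defect}, the other two are bounded by the integral of $C(\mathfrak e+\ep^{-2}D)=C\ep^2(\CE+\CD)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $(\bar u,\bar\theta)$ be a lifting and put $\varphi=\bar u\cdot v+\frac12\bar\theta(|v|^2-5)$, so that $\varphi=\varphi_w$ on $\pa\Omega$. Divide \eqref{ent} by $\ep^2$ and subtract the time integral of \eqref{cons} with $\xi=\varphi$. By \eqref{slow} and Lemmas \ref{lem31} and \ref{lem32},
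\begin{multline}\label{mod}
\CH(t)-\iint\varphi y\mu\Big|_0^t+\int_0^t\!\!\int_\Omega\CD+\frac12\int_0^t\!\!\int_{\pa\Omega}\CD_w\\
\le\CH(0)-\int_0^t\!\!\int_\Omega\big(\pa_t\bar u\cdot u_\ep+\pa_t\bar\theta\,\sigma_\ep+\na\bar u:\sA_\ep+\na\bar\theta\cdot\sB_\ep\big)+\CR_\ep(t),
\end{multline}
where
\begin{equation}\label{rem}
\CR_\ep(t)=C\ep\big(1+t+\CH(0)+\CH(t)\big)+C\int_0^t\!\!\int_\Omega\big(\ep\CE+\ep\CD+\sqrt{\CD\CZ}\big).
\end{equation}

Choose a lifting on $[0,\infty)\times\bar\Omega$ that is bounded together with its derivatives. The moments of $y$ are bounded in $L^2(\Omega)$ by $C\sqrt\CH$. By \eqref{linear}, for every $\eta>0$,
\[
\int_\Omega\big(|\sA_\ep|+|\sB_\ep|+\CE+\sqrt{\CD\CZ}\big)\le\eta\int_\Omega\CD+C_\eta(1+\CH).
\]
Taking $\eta$ and $\ep_0$ small, we arrive at
\[
\CH(t)+\int_0^t\!\!\int_\Omega\CD+\int_0^t\!\!\int_{\pa\Omega}\CD_w\lesssim1+t+\CH(0)+\int_0^t\CH .
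\]
Gronwall's inequality yields \eqref{main}. The bound on $H$ passes to weak limits by convexity. \qed

\section{Compactness of fluctuations}

In this section and the next, $F=F_\ep$ are admissible solutions of index $N_\ep\to\infty$, with data as in Theorem \ref{thm2}. We fix $T$, put $\Omega_T=(0,T)\times\Omega$, and let constants depend on $T$ and on the data. By Theorem \ref{thm1},
\begin{equation}\label{bounds}
\sup_{t\le T}\CH(t)+\int_{\Omega_T}(\CD+\CE)+\int_0^T\!\!\int_{\pa\Omega}\CD_w\lesssim1 .
\end{equation}
In particular, $y\sqrt\mu$ is bounded in $L^\infty_tL^2_{x,v}$. By \eqref{dense2},
\begin{equation}\label{same}
\sup_{t\le T}\iint\jv^2\Big|\frac{F-\mu}\ep-y\mu\Big|\dd v\dd x\lesssim\ep^{1/3}.
\end{equation}

\subsection{Velocity averages up to the boundary}
Since $p'-p=2q\sqrt F(\sqrt{\mu_1}+h_1)+q^2$, we have
\begin{equation}\label{transp}
\CT y=G_2+\ep G_1,
\end{equation}
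where
\[
G_2=\frac{2\chi\sqrt F}{\ep^2\mu}\iint B_Nq\sqrt{\mu_1}\dd\omega\dd v_1,\qquad
G_1=\frac{\chi}{\ep^3\mu}\iint B_N\big(2\sqrt F\,qh_1+q^2\big)\dd\omega\dd v_1 .
\]
For each $R$, the Cauchy--Schwarz inequality, \eqref{q} and \eqref{weight} give
\[
\int_{V_R}G_2^2\dd v\le C_R\CD,\qquad\int_{V_R}|G_1|\dd v\le C_R\big(\sqrt{\CD\CE}+\ep\CD\big).
\]
So $G_2$ is bounded in $L^2$, and $G_1$ in $L^1$, on $\Omega_T\times V_R$. Let $\Omega^d$ be the set of points of $\Omega$ within distance $d$ of $\pa\Omega$.

\begin{lemma}\label{lem41}
For each $R$ and all small $d$,
\[
\int_0^T\!\!\int_{\pa\Omega}\int_{V_R}(v\cdot n)^2y^2+\frac1d\int_0^T\!\!\int_{\Omega^d}\int_{V_R}(v\cdot n)^2y^2\le C_R .
\]
\end{lemma}

\begin{proof}
Since $\ep|y|\le9$, the function $\CT(y^2)=2yG_2+2\ep yG_1$ is bounded in $L^1(\Omega_T\times V_R)$. Green's formula for $(v\cdot n)y^2$ bounds the first term. For the second, apply it to $\zeta_d(v\cdot n)y^2$ with $\zeta_d=\min\{\operatorname{dist}(x,\pa\Omega)/d,1\}$. There is no boundary term, and on $V_R$
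\[
v\cdot\na_x(\zeta_d\,v\cdot n)=-d^{-1}(v\cdot n)^2\one_{\Omega^d}+O(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem42}
Let $m_\ep=\int_{V_R}\xi y\dd v$ or $m_\ep=\int_{V_R}\xi|y|\dd v$, with $\xi(v)$ bounded. For every $\eta>0$ there is a family $m_\ep^\sharp$, bounded in $L^2_tH^{1/2}_x\cap L^\infty_tL^2_x$, such that $\|m_\ep-m^\sharp_\ep\|_{L^2(\Omega_T)}\le\eta$ for all $\ep$.
\end{lemma}

\begin{proof}
Splitting the velocity integral at $|v\cdot n|=\sqrt d$ gives, on $\Omega^d$,
\[
m_\ep^2\lesssim d^{-1/2}\int_{V_R}(v\cdot n)^2y^2\dd v+d^{1/2}\int_{V_R}y^2\dd v .
\]
By Lemma \ref{lem41}, $\int_0^T\int_{\Omega^d}m_\ep^2\lesssim\sqrt d$. Also, $m_\ep$ is bounded in $L^\infty_tL^2_x$. Hence it suffices to treat $\zeta m_\ep$ for a fixed $\zeta\in C_c^\infty(\Omega_T)$.

Let $f=\zeta y$ or $f=\zeta|y|$, extended by zero to $\R\times\R^3\times V_R$. Then $\CT f=\tilde G_2+\ep\tilde G_1$, with $\tilde G_2$ bounded in $L^2$ and $\tilde G_1$ bounded in $L^1$. For $0<\tau<1$, the operator
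\[
(1+\tau\CT)^{-1}f=\int_0^\infty e^{-s}f(t-\ep\tau s,x-\tau sv,v)\dd s
\]
is a contraction on $L^1$, on $L^2$ and on $L^\infty_tL^2_{x,v}$. Apply it to $(1+\tau\CT)f=f+\tau\tilde G_2+\tau\ep\tilde G_1$ and average in $v$. We obtain
\[
\zeta m_\ep=m^0+m^2+m^1,\qquad\|m^2\|_{L^2}\lesssim\tau,\qquad\|m^1\|_{L^1}\lesssim\ep\tau,
\]
where $m^0=\int_{V_R}\xi(1+\tau\CT)^{-1}f\dd v$. For all $s\in\R$ and $k\in\R^3\setminus\{0\}$,
\[
\int_{V_R}|1+i\tau(\ep s+v\cdot k)|^{-2}\dd v\lesssim(\tau|k|)^{-1}.
\]
By Plancherel's theorem in $(t,x)$, the family $m^0$ is thus bounded in $L^2_tH^{1/2}_x$ for fixed $\tau$.

There is $M$ with $|\zeta m_\ep|\le M/\ep$. Let $m^\sharp_\ep$ be $m^0$ truncated at the levels $\pm M/\ep$. Truncation does not increase the norms in the statement, and
\[
|\zeta m_\ep-m^\sharp_\ep|\le\min\{|m^2|+|m^1|,\,2M/\ep\}.
\]
Therefore $\|\zeta m_\ep-m_\ep^\sharp\|_{L^2}^2\lesssim\|m^2\|_{L^2}^2+\ep^{-1}\|m^1\|_{L^1}\lesssim\tau$, and we take $\tau$ small.
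\end{proof}

The space in Lemma \ref{lem42} embeds in $L^{8/3}(\Omega_T)$, so $m_\ep^2$ is uniformly integrable on $\Omega_T$. In addition, $H^{1/2}(\Omega)$ embeds compactly in $L^2(\Omega)$, and velocities outside $V_R$ contribute uniformly little to the moments of $y\mu$. Consequently, if bounded operators $A_j$ on $L^2(\Omega)$ tend to zero strongly, then
\begin{equation}\label{xcomp}
\lim_{j\to\infty}\sup_\ep\|A_jm_\ep\|_{L^2(\Omega_T)}=0\qquad\text{for }m_\ep=\rho_\ep,\ u_\ep,\ \theta_\ep .
\end{equation}

\subsection{Absence of concentration}

\begin{lemma}\label{lem43}
The family $\|\hat h\|^2$ is uniformly integrable on $\Omega_T$. The functions $2\hat h-a_\ep\sqrt\mu$, $(y-a_\ep)\sqrt\mu$ and $\hat h\one_S$ tend to zero in $L^2(\Omega_T\times\R^3)$, and $\CZ\to0$ in $L^1(\Omega_T)$.
\end{lemma}

\begin{proof}
Fix $R\ge10$. Let $m=\int_{V_R}|y|\dd v$, and let $\beta$ be the integral of $h^2$ over $\{|v|>R\}\cup\{F>R\mu\}$. By \eqref{weight}, and because $\Psi(F|\mu)\gtrsim F\log R$ when $F>R\mu$, we have $\beta\lesssim\mathfrak e/\log R$. On the complementary set, $|h|\le C_R\min\{\ep|y|,1\}$. We claim that
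\begin{equation}\label{claim}
\|h\|^2\le C\beta+C_R(\ep^2m^2+D),
\end{equation}
with $C$ independent of $R$.

The range of $\bP$ has finite dimension, so
\[
\|\bP h\|\lesssim\|\bP h\|_{L^1(V_1)}\lesssim\sqrt\beta+C_R\ep m+\|h^\perp\|_- .
\]
Also, $\|h\|\le\sqrt\beta+\|\bP h\|+C_R\|h^\perp\|_-$. With \eqref{relax}, these two bounds prove \eqref{claim} whenever $\|h\|\le\eta_R$, for a suitably small $\eta_R>0$. If $\|h\|>\eta_R$, then
\[
\|h\|^2\le\beta+C_R\ep m\le\beta+\tfrac12\|h\|^2+\tfrac12C_R^2\eta_R^{-2}\ep^2m^2 ,
\]
and \eqref{claim} follows again.

By \eqref{claim} and \eqref{bounds}, for every measurable $U\subset\Omega_T$,
\[
\int_U\|\hat h\|^2\le\frac C{\log R}+C_R\Big(\int_Um^2+\ep^2\Big).
\]
Since $m^2$ is uniformly integrable for each $R$, the first assertion follows.

By \eqref{relax}, $\|\hat h^\perp\|_-\lesssim\ep\sqrt\CD+\|\hat h\|\min\{1,\ep\|\hat h\|\}$. The right side tends to zero in $L^2(\Omega_T)$ by uniform integrability. By \eqref{weight}, $\jv\hat h^\perp$ is bounded in $L^2(\Omega_T\times\R^3)$, so $\hat h^\perp\to0$ in that space. It follows that $\hat h^2$ is uniformly integrable and tight in all variables. Since $h/\sqrt\mu\to0$ locally in measure, we get
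\[
|\hat h|\min\{1,|h|/\sqrt\mu\}\to0\qquad\text{in }L^2(\Omega_T\times\R^3).
\]
Up to a constant, this function dominates both $|\hat h|\one_S$ and, by \eqref{r}, $|y\sqrt\mu-2\hat h|$. This proves the three limits in $L^2$. Finally, H\"older's inequality and \eqref{dense} give
\[
\CZ\lesssim\|\hat h\one_S\|\,\CE^{1/2}+\|\hat h\one_S\|^{1/2}\CE^{3/4},
\]
which tends to zero in $L^1(\Omega_T)$.
\end{proof}

As a consequence, $\mathfrak d_\xi\to0$ in $L^1(0,T)$ in \eqref{cons}, and $\CR_\ep\to0$ uniformly on $[0,T]$ in \eqref{mod}.

\section{Fluid limit}

We extract subsequences without relabeling. By Lemma \ref{lem43}, $y\sqrt\mu\wto g\sqrt\mu$ in $L^2$, where
\[
g=\rho+u\cdot v+\theta\frac{|v|^2-3}2,\qquad \rho,u,\theta\in L^\infty(0,T;L^2(\Omega)).
\]
By \eqref{same}, $(F-\mu)/\ep\wto g\mu$ in the sense of Theorem \ref{thm2}. Conservation of mass gives $\int_\Omega\rho\dd x=0$.

\subsection{Stress and heat flux}

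\begin{lemma}\label{lem51}
We have $\rho,u,\theta\in L^2(0,T;H^1)$, $\dv u=0$ and $\na(\rho+\theta)=0$. Weakly in $L^1(\Omega_T)$,
\begin{equation}\label{fluxlim}
\begin{aligned}
\sA_\ep-u_\ep\otimes u_\ep+\tfrac13|u_\ep|^2I&\wto-\nu_*(\na u+\na u^{\mathsf T}),\\
\sB_\ep-\tfrac52\theta_\ep u_\ep&\wto-\tfrac52k_*\na\theta .
\end{aligned}
\end{equation}
For each $R$, $G_2\wto v\cdot\na_xg$ in $L^2(\Omega_T\times V_R)$. For each $t\le T$,
\begin{equation}\label{disslim}
\liminf_{\ep\to0}\int_0^t\!\!\int_\Omega\CD\ge\int_0^t\!\!\int_\Omega\Big(\nu_*(\na u+\na u^{\mathsf T}):\na u+\frac52k_*|\na\theta|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $z_\ep=(\ep^{-2}h-\frac18a_\ep^2\sqrt\mu)^\perp$ and $f=\frac12a_\ep\sqrt\mu$. Since $(a_\ep+a_{\ep,1})^2$ is unchanged by collisions, $\frac18\ell(a_\ep^2\sqrt\mu)=f'f_1'-ff_1$. By \eqref{q} and Lemma \ref{lem43},
\begin{equation}\label{z}
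\ell(z_\ep)+\ep^{-2}q=(\hat h'\hat h_1'-\hat h\hat h_1)-(f'f_1'-ff_1)\to0\quad\text{in }L^1(\Omega_T;L^2(\mathrm d\Sigma)).
\end{equation}
Where $\int F\dd v\le2$, Lemma \ref{lem21} then gives $\|z_\ep\|_-\le C\sqrt\CD+o(1)$, with an error that tends to zero in $L^1(\Omega_T)$. The set where $\int F\dd v>2$ has measure $O(\ep^2)$, and on it $\|z_\ep\|_-\lesssim\|\hat h\|^2$. By uniform integrability, the same bound therefore holds on all of $\Omega_T$.

So, for the norm $\|\cdot\|_-$, the function $z_\ep\one_{\{\|z_\ep\|_-\le2C\sqrt\CD\}}$ is bounded in $L^2(\Omega_T)$ and differs from $z_\ep$ by $o(1)$ in $L^1(\Omega_T)$. Let $z=z^\perp$ be its weak limit.

The functions $\ep^{-2}(B_N/B)^{1/2}q$ are bounded in $L^2(B\dd\Sigma\dd x\dd t)$. The ratio $B_N/B\le1$ tends to $1$ locally in measure, so by \eqref{z} their weak limit is $-\ell(z)$. In particular,
\begin{equation}\label{lsc}
\int_0^t\!\!\int_\Omega\int B\,\ell(z)^2\dd\Sigma\le\liminf_{\ep\to0}\int_0^t\!\!\int_\Omega\CD .
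\end{equation}
It follows that $\nu^{-1/2}Lz\in L^2$. Moreover, $\sqrt\nu z\in L^2$. This is immediate for $\kappa\le0$, and for $\kappa>0$ it follows from $\nu z=Lz+Kz$.

Since $\chi\sqrt{F/\mu}\to1$ boundedly and locally in measure, we get $G_2\wto-2\mu^{-1/2}Lz$. Passing to the limit in \eqref{transp} yields
\begin{equation}\label{kin}
\sqrt\mu\,v\cdot\na_xg=-2Lz .
\end{equation}
The coefficients of the polynomial $v\cdot\na_xg$ thus lie in $L^2(\Omega_T)$. This means that $\na\rho$, $\na\theta$ and $\na u+\na u^{\mathsf T}$ do, and Korn's inequality gives $u\in L^2(0,T;H^1)$. Applying $\bP$ to \eqref{kin} gives $\dv u=0$ and $\na(\rho+\theta)=0$. Hence
\[
2z=-L^{-1}\big(\sqrt\mu\,(\sA:\na u+\sB\cdot\na\theta)\big).
\]
Now \eqref{disslim} follows from \eqref{lsc}, \eqref{coer} and \eqref{coef}.

It remains to prove \eqref{fluxlim}. We have
\[
\int\jv^3\big|\ep^{-2}r-\tfrac14a_\ep^2\mu\big|\dd v\to0\qquad\text{in }L^1(\Omega_T).
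\]
Indeed, on $V_R$ this follows from \eqref{r} and Lemma \ref{lem43}, and the tails are uniformly small by \eqref{weight}. Therefore, by \eqref{r},
\[
\sA_\ep=2\langle\sA\sqrt\mu,z_\ep\rangle+\frac12\int\sA a_\ep^2\mu\dd v+o(1)\qquad\text{in }L^1(\Omega_T),
\]
and likewise for $\sB_\ep$. The Gaussian integrals equal $u_\ep\otimes u_\ep-\frac13|u_\ep|^2I$ and $\frac52\theta_\ep u_\ep$ respectively. The formula for $z$ and \eqref{coef} complete the proof.
\end{proof}

Since $\Omega$ is connected and $\int_\Omega\rho\dd x=0$, we obtain
\begin{equation}\label{bouss}
\rho=\frac1{|\Omega|}\int_\Omega\theta\dd x-\theta,\qquad\sigma:=\frac32\theta-\rho=\frac52\CM\theta .
\end{equation}

\subsection{Boundary values}

\begin{lemma}\label{lem52}
On $(0,T)\times\pa\Omega$, $u=u_w$ and $\theta=\theta_w$.
\end{lemma}

\begin{proof}
For incoming velocities, $\ep y=\min\{J\mu_w/\mu,10\}-1$. So Lemma \ref{lem41} shows that $J\to c_0$ in measure. On $V_R$ we have
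\[
c_0\mu_w/\mu=1+\ep\big(\varphi_w+\tfrac12\theta_w\big)+O(\ep^2).
\]
Put $j_\ep=\ep^{-1}(\min\{J/c_0,10\}-1)$. Then
\[
\ep^{-1}\big(\min\{F_w/\mu,10\}-1\big)-j_\ep
\]
is bounded on $V_R$ and converges in measure to $\varphi_w+\frac12\theta_w$. By \eqref{lip} and \eqref{bounds}, replacing $F_w$ by $F$ here causes an error $O(\sqrt\ep)$ in $L^1(|v\cdot n|\dd v\dd S_x\dd t)$. Thus $y-j_\ep\to\varphi_w+\frac12\theta_w$ in this space, on $(0,T)\times\pa\Omega\times V_R$.

Let $\xi\in C_c^\infty((0,T)\times\bar\Omega\times\R^3)$ satisfy $[\xi]_n=0$ on $\pa\Omega$. Then $j_\ep$ drops out of Green's formula for $\xi y$. Passing to the limit with Lemma \ref{lem51} gives
\[
\int_0^T\!\!\int_{\pa\Omega}[\xi\varphi_w]_n=\int_0^T\!\!\iint v\cdot\na_x(\xi g)=\int_0^T\!\!\int_{\pa\Omega}[\xi g]_n .
\]
Hence the trace of $g$ differs from $\varphi_w$ by a function of $(t,x)$ alone. Comparing the coefficients of $v$ and $|v|^2$ proves the lemma.
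\end{proof}

\subsection{Acoustic waves}
The energy inequality requires test functions that do not vanish at the wall. We therefore use the Neumann eigenfunctions, as in \cite{LM1}.

\begin{lemma}\label{lem53}
We have $\mathbb Pu_\ep\to u$ and $\sigma_\ep\to\sigma$, strongly in $L^2(\Omega_T)$ and weakly in $L^2(\Omega)$ uniformly in $t$. Let $w$ and $\vartheta$ be smooth on $[0,T]\times\bar\Omega$, with $\dv w=0$ and $w\cdot n=0$ on $\pa\Omega$. Then, for each $t\le T$,
\[
\int_0^t\!\!\int_\Omega\big(u_\ep\otimes u_\ep-u\otimes u\big):\na w\to0,\qquad
\int_0^t\!\!\int_\Omega(\theta_\ep u_\ep-\theta u)\cdot\na\vartheta\to0 .
\]
\end{lemma}

\begin{proof}
Use \eqref{cons} and \eqref{slow} with $w,\vartheta\in C_c^\infty(\Omega)$ and $\dv w=0$. By \eqref{linear}, $\sA_\ep$ and $\sB_\ep$ are bounded in $L^2_tL^1_x$, and $\mathfrak d_\xi\to0$ in $L^1_t$. Hence $\int_\Omega w\cdot u_\ep$ and $\int_\Omega\vartheta\sigma_\ep$ are equicontinuous in $t$. Together with \eqref{xcomp}, this proves the first assertion. Here $\mathbb Pu=u$ by Lemmas \ref{lem51} and \ref{lem52}.

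Put $\varpi_\ep=\rho_\ep+\theta_\ep$, and let $\phi_0,\phi_1,\dots$ be the eigenfunctions of the Neumann Laplacian. Let $\varpi$ be the projection of $\varpi_\ep$ onto $\operatorname{span}\{\phi_i\}_{i\le j}$, and let $\na\psi$ be the projection of $u_\ep$ onto $\operatorname{span}\{\na\phi_i\}_{i\le j}$. Both depend on $\ep$. By \eqref{xcomp}, the differences $\varpi_\ep-\varpi$ and $u_\ep-\mathbb Pu_\ep-\na\psi$ tend to zero in $L^2(\Omega_T)$ as $j\to\infty$, uniformly in $\ep$. So we may fix $j$.

The invariants $\frac13\phi_i|v|^2$ and $\na\phi_i\cdot v$ are even. Insert them in \eqref{cons} and multiply by $\ep$. By \eqref{wall1} and \eqref{bounds}, the boundary terms are $O(\sqrt\ep)$ in $L^2_t$. Using $\frac13|v|^2v=\frac23\sB+\frac53v$, we find
\begin{equation}\label{wave}
\ep\pa_t\varpi+\tfrac53\Delta\psi=o(1),\qquad\ep\pa_t\na\psi+\na\varpi=o(1).
\end{equation}
The errors tend to zero in $L^1_t$, with values in a fixed finite-dimensional space of smooth functions. In particular $\na\psi\wto0$. Since $\varpi$ and $\na\psi$ are bounded in $t$, \eqref{wave} also gives
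\begin{align*}
\dv(\na\psi\otimes\na\psi)&=-\tfrac35\ep\pa_t(\varpi\na\psi)+\na\big(\tfrac12|\na\psi|^2-\tfrac3{10}\varpi^2\big)+o(1),\\
\dv(\varpi\na\psi)&=-\ep\pa_t\big(\tfrac12|\na\psi|^2+\tfrac3{10}\varpi^2\big)+o(1).
\end{align*}
Since $n\cdot\na\psi=0$ on $\pa\Omega$, integration by parts shows that
\[
\int_0^t\!\!\int_\Omega\na\psi\otimes\na\psi:\na w\to0,\qquad\int_0^t\!\!\int_\Omega\varpi\na\psi\cdot\na\vartheta\to0 .
\]
Finally, write $\theta_\ep=\frac25(\sigma_\ep+\varpi_\ep)$. Every other term of $u_\ep\otimes u_\ep$ and $\theta_\ep u_\ep$ contains one of the strongly convergent factors $\mathbb Pu_\ep$ or $\sigma_\ep$, and so passes to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Consider admissible solutions first. We pass to the limit in \eqref{cons} and \eqref{slow}, with $w$ and $\vartheta$ compactly supported in $[0,T)\times\Omega$ and $\dv w=0$. By Lemmas \ref{lem51} and \ref{lem53} and by \eqref{bouss}, this gives the weak form of \eqref{NSF}. The initial values are those stated, by \eqref{same} at $t=0$. The boundary values are given by Lemma \ref{lem52}, and weak continuity in time by Lemma \ref{lem53}.

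To prove \eqref{energy}, we let $\ep\to0$ in \eqref{mod}. Apply \eqref{young} with $s=\ep\xi$, for bounded $\xi$, and then optimize in $\xi$. For every continuous $\zeta(t)\ge0$ this gives
\[
\liminf_{\ep\to0}\int_0^T\zeta\CH\ge\frac12\int_0^T\zeta\iint g^2\mu=\int_0^T\zeta\int_\Omega\Big(\frac12|u|^2+\frac54\theta\CM\theta\Big).
\]
We have $\CR_\ep\to0$, and the remaining terms of \eqref{mod} are handled by Lemmas \ref{lem51} and \ref{lem53}. Hence, for a.e.\ $t$,
\begin{multline*}
\int_\Omega\Big(\frac12|u|^2+\frac54\theta\CM\theta-\bar u\cdot u-\frac52\bar\theta\CM\theta\Big)\Big|_0^t\\
+\int_0^t\!\!\int_\Omega\Big(\nu_*(\na u+\na u^{\mathsf T}):\na(u-\bar u)+\frac52k_*\na\theta\cdot\na(\theta-\bar\theta)\Big)\\
\le d_0-\int_0^t\!\!\int_\Omega\Big(\pa_t\bar u\cdot u+\frac52\pa_t\bar\theta\,\CM\theta+u\otimes u:\na\bar u+\frac52\theta u\cdot\na\bar\theta\Big).
\end{multline*}
The term containing $\na u^{\mathsf T}$ vanishes, because $\dv u=0$ and $u-\bar u\in H_0^1$. Since $u$ is also tangent to $\pa\Omega$, we have $\int_\Omega u\cdot\na|\bar u|^2=\int_\Omega u\cdot\na\bar\theta^2=0$. Adding $\int_\Omega(\frac12|\bar u|^2+\frac54\bar\theta\CM\bar\theta)\big|_0^t$ to both sides now gives \eqref{energy}. A diagonal argument covers all $T$.

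Now let $F_\ep$ be DiPerna--Lions solutions. The bound \eqref{same} and the $L^2$ bound on $y\sqrt\mu$ use only the estimate of $H$ in Theorem \ref{thm1}. So $(F_\ep-\mu)/\ep$ is weakly compact in the weighted space $L^1$. Fix a countable family of test functions that is dense in $C_c([0,\infty)\times\bar\Omega\times\R^3)$.

For the $j$-th value of $\ep$, choose an admissible solution $\tilde F_\ep$ with the same datum and index at least $j$, such that $\ep^{-1}(F_\ep-\tilde F_\ep)$ is at most $1/j$ in absolute value when tested against each of the first $j$ test functions. This is possible by the definition of $F_\ep$. The two sequences of fluctuations then have the same weak limit points, and the case already proved applies to $\tilde F_\ep$. \qed

\subsection{Proof of Corollary \ref{cor}}
Use the given smooth solution as the lifting, and put $w=u-\bar u$ and $\vartheta=\theta-\bar\theta$. By \eqref{NSF} for $(\bar u,\bar\theta)$, inequality \eqref{energy} becomes
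\begin{multline*}
E(t)+\int_0^t\!\!\int_\Omega\Big(\nu_*|\na w|^2+\frac52k_*|\na\vartheta|^2\Big)\\
\le E(0)+d_0-\int_0^t\!\!\int_\Omega\Big((w\cdot\na\bar u)\cdot w+\frac52\vartheta\,w\cdot\na\bar\theta\Big).
\end{multline*}
In case (1), $E(0)+d_0=0$, and Gronwall's inequality gives $E\equiv0$. All limit points therefore coincide. In case (2), Poincar\'e's inequality absorbs the last integral when $c_*$ is small. \qed

\section{Appendix}

The construction below is classical in spirit, see \cite{DL,AM}. We include it because our wall both moves and has variable temperature.

\begin{proposition}\label{exist}
Suppose that $N<\infty$, $\frac12\le T_w\le\frac32$ and $H(F_0)<\infty$. Then there is an admissible solution of index $N$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $\ep$, $N$ and $T$. Let $X=L^1(\jv^2\dd v\dd x)$, and note that $F_0\in X$.

\medskip\noindent\emph{Step 1. The linear problem.}
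Consider $\CT F=G$ with $F_0\ge0$, $0\le G\in L^1(0,T;X)$ and incoming data $\lambda J\mu_w$, where $\frac12\le\lambda<1$. The wall multiplies the mass flux by $\lambda$, so iteration along characteristics converges. The incoming energy flux is at most $CJ$.

Apply Green's formula with the multipliers $1$, $|v|^2$ and $v\cdot n$. The first bounds $\|F(t)\|_{L^1}$ by the data. The second bounds $\|F(t)\|_X$ and the outgoing energy flux by the data and $\int_0^t\int_{\pa\Omega}J$. The third bounds $\int_0^t\int_{\pa\Omega}J$ by the data, $\|\jv F(t)\|_{L^1}$ and $\int_0^t\|F\|_X$. Since $\|\jv F\|_{L^1}\le\eta\|F\|_X+C_\eta\|F\|_{L^1}$, Gronwall's inequality gives bounds that are uniform in $\lambda$.

The monotone limit as $\lambda\uparrow1$ satisfies \eqref{BC} and has finite mass and energy fluxes. The multiplier $\operatorname{sgn}F$ gives uniqueness. So the solution operator is linear, positive, and bounded both in $L^1$ and in $X$.

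\medskip\noindent\emph{Step 2. The nonlinear problem.}
The map $Q_N$ is globally Lipschitz in $L^1$. Its gain and loss terms are bounded in $X$ by $C\|F\|_X$, and the loss term is at most $4\pi N^2F$. With $c=4\pi N^2/\ep$, the iteration
\[
\CT F^{j+1}+cF^{j+1}=\ep^{-1}Q_N(F^j,F^j)+cF^j
\]
therefore preserves positivity, stays bounded in $L^\infty(0,T;X)$ and converges in $C([0,T];L^1)$. By Step 1, the limit satisfies (i). Green's formula gives (ii).

\medskip\noindent\emph{Step 3. The entropy inequality.}
Let $\Psi_k$ be the convex function with $\Psi_k(1)=0$ whose derivative is $\log s$ truncated at $\pm k$. Then $0\le\Psi_k\uparrow\Psi(\cdot|1)$. Put $l=\log(F/\mu)$ and $l^k=\Psi_k'(F/\mu)$. Green's formula gives
\begin{equation}\label{entk}
\iint\mu\Psi_k(F/\mu)\Big|_0^t+\frac1\ep\int_0^t\!\!\int_{\pa\Omega}[\mu\Psi_k(F/\mu)]_n+\frac1{4\ep^2}\int_0^t\!\!\int_\Omega\int B_N(p-p')\,\delta l^k\dd\Sigma=0 .
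\end{equation}

Suppose that $p\ge p'$. Since truncation is odd and $1$-Lipschitz,
\[
(l^k)'+(l^k)_1'\le\min\{2k,(l+l_1)_+\}\le2(|l^k|+|l_1^k|).
\]
Hence $(p-p')\delta l^k\ge-3p(|l^k|+|l_1^k|)$, and the case $p\le p'$ is symmetric. The integral of this lower bound against $B_N\dd\Sigma$ is at least
\[
-C\int F|l^k|\dd v\ge-C\int\big(\mu\Psi_k(F/\mu)+F+\mu\big)\dd v .
\]

At the wall, put $s=J/c_0$ and $\gamma=c_0\mu_w/\mu$. By Jensen's inequality, the outgoing integral is at least $c_0\Psi_k(s)$. For the incoming integral, we use
\[
\Psi_k(s\gamma)\le\Psi_k(s)+s(\gamma-1)\Psi_k'(s)+s|\gamma-1||\log\gamma|
\]
and the fact that $(\gamma-1)\mu$ has zero incoming flux. This gives $[\mu\Psi_k(F/\mu)]_n\ge-CJ$.

Gronwall's inequality now bounds the first integral in \eqref{entk} uniformly in $k$, so $H(F(t))$ is locally bounded. Both lower bounds are then dominated by integrable functions, and Fatou's lemma lets us send $k\to\infty$. Since $[F]_n=0$,
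\[
[\Psi(F|\mu)]_n=D_w+[F\log(\mu_w/\mu)]_n=D_w+\ep T_w^{-1}[\varphi_wF]_n .
\]
This proves \eqref{ent}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} L. Arkeryd and C. Cercignani, A global existence theorem for the initial-boundary value problem for the Boltzmann equation when the boundaries are not isothermal, \emph{Arch. Rational Mech. Anal.} 125 (1993), 271--287.
\end{thebibliography}

\end{document}
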